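\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\newcommand{\STAB}{\mathop{\mathrm{STAB}}}
\newcommand{\xc}{\mathop{\mathrm{xc}}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\title{Smaller Linear Programs for Stable Sets in Perfect Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the stable set polytope of every perfect graph on $n$ vertices is the projection of a polytope with $n^{O(\sqrt{\log n}\,\log\log n)}$ facets. To our knowledge, this is the first improvement in the order of the exponent since Yannakakis obtained $n^{O(\log n)}$ in 1988. The bound comes from a deterministic protocol that solves the clique vs.\ stable set problem on perfect graphs with $O(\log^{3/2}n\,\log\log n)$ bits, whereas general graphs require almost $\log^2 n$ bits. Whether polynomial size can be achieved remains open.
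\end{abstract}

\section{Introduction}

A stable set of maximum weight in a perfect graph can be found in polynomial time by semidefinite programming~\cite{GLS}. It is not known whether a linear program (LP) of polynomial size can express the same problem. Yannakakis~\cite{Yan} raised this question together with the corresponding questions for the traveling salesman and matching polytopes. The other two have been answered~\cite{FMPTW,Rot}.

For perfect graphs, Yannakakis constructed an LP of size $n^{O(\log n)}$. His construction rests on a communication protocol that works for every graph, and for general graphs that protocol is essentially optimal. An improvement therefore has to exploit perfection. Such improvements were known only for subclasses of perfect graphs.

We show that the exponent $\log n$ can be replaced by $\sqrt{\log n}\,\log\log n$ for \emph{all} perfect graphs. This settles whether Yannakakis's bound is tight for perfect graphs. It falls short of answering his original question, since our LP is still of superpolynomial size. (Logarithms are binary throughout.)

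\subsection{State of the Art}

\paragraph{From Polytopes to Protocols}
The stable set polytope $\STAB(G)$ is the convex hull of the characteristic vectors of the stable sets of $G$. Its \emph{extension complexity} $\xc(\STAB(G))$ is the least number of facets of a polytope that projects onto it. This number equals the nonnegative rank of the slack matrix~\cite{Yan}. Its logarithm is essentially the cost of computing the slack matrix in expectation by a randomized protocol~\cite{FFGT}.

Fiorini, Massar, Pokutta, Tiwary and de Wolf~\cite{FMPTW} showed that semidefinite formulations correspond in the same way to one-way quantum protocols. In this language, turning a small semidefinite formulation into a small LP means simulating a quantum protocol classically. They exhibited a matrix for which simulation is exponentially expensive, and deduced that some stable set polytopes have extension complexity $2^{\Omega(\sqrt n)}$. For perfect graphs they gave a quantum protocol with $\log n+O(1)$ qubits. We look for a cheap classical protocol for the same slack matrix. The protocol that we find is combinatorial.

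\paragraph{Cliques vs.\ Stable Sets}
Alice holds a clique $Q$ of $G$, Bob holds a stable set $S$, and they must decide whether $Q\cap S=\emptyset$. Yannakakis's protocol uses $O(\log^2n)$ bits: in each round a player names a vertex, and half of the graph is discarded. For general graphs, $\log^{2-o(1)}n$ bits are necessary~\cite{GPW}, even for certifying disjointness nondeterministically~\cite{Goos,BBGJK}.

Certifying disjointness amounts to giving a \emph{CS-separator}, that is, a family of vertex sets such that for all disjoint $Q$ and $S$ some member contains $Q$ and avoids $S$. Even for the size of CS-separators, we know of no earlier bound better than $n^{O(\log n)}$ that covers all perfect graphs; see~\cite{Lov,BLT,LT}.

\paragraph{Pure Pairs}
Two disjoint vertex sets form a \emph{pure pair} if either all edges or no edges between them are present. Given a pure pair, one bit of communication rules out one of the two sets. Hence a hereditary class with pure pairs of linear size has polynomial CS-separators, as Bousquet, Lagoutte and Thomass\'e observed~\cite{BLT}. Fox~\cite{Fox} showed that perfect graphs need not have such pairs.

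The work closest to ours is that of Scott, Seymour and Spirkl~\cite{SSS}. For each $a>0$ they find $\varepsilon>0$ such that perfect graphs have pure pairs of sizes $\varepsilon n$ and $\varepsilon n^{1-a}$. For fixed $a$, these pairs again lead to $O(\log^2n)$ bits.

\subsection{Our Contribution}

We prove one result about the structure of perfect graphs and one about communication.

\begin{itemize}
\item We show that any two disjoint vertex sets of a perfect graph contain either a pure pair with one large side, or large subsets between which the edge density is extremely close to $0$ or $1$ (Theorems~\ref{thm:one} and~\ref{thm:two}). Here ``large'' means a fixed constant fraction, however extreme the density is required to be. The two given sets may have very different sizes.

\item We use this to solve the clique vs.\ stable set problem on perfect graphs with $O(\log^{3/2}n\,\log\log n)$ bits (Theorem~\ref{thm:protocol}). Either a constant fraction of the graph can be discarded cheaply, or $O(\log\log n)$ named vertices shrink the graph by a factor $2^{\Omega(\sqrt{\log n})}$. As a consequence, perfect graphs have extended formulations and CS-separators of size $n^{O(\sqrt{\log n}\,\log\log n)}$ (Theorem~\ref{thm:main}).
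\end{itemize}

\subsection{Other Related Work}

Lagoutte and Trunck~\cite{LT} found quadratic CS-separators for perfect graphs without balanced skew partitions. Hu and Laurent~\cite{HL} studied how extension complexity behaves under decompositions of perfect graphs. Aprile et al.~\cite{AFFHM} proved an $\Omega(n\log n)$ lower bound for bipartite graphs. No superpolynomial lower bound is known for perfect graphs.

Several of our tools come from the study of pure pairs. These include the initial use of R\"odl's theorem and the device of enlarging a set until its neighborhood reaches a prescribed size~\cite{CSSS1,CSSS2}. They also include passing to an expanding subgraph before a breadth-first search~\cite{SSS}. The use of a forbidden $5$-cycle to force a pure pair between private neighborhoods is familiar from~\cite{CSSS3}. We do not use the decomposition theorem for perfect graphs.

\subsection{Organization}

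Section~\ref{sec:prelim} recalls how protocols give LPs. Section~\ref{sec:holes} finds odd holes in several configurations of two vertex sets, and Section~\ref{sec:structure} combines these into the structure theorems. Section~\ref{sec:protocol} gives the protocol and the main result. We end with remarks in Section~\ref{sec:remarks}.

\section{Protocols and Extended Formulations}\label{sec:prelim}

We use the following form of the factorization theorem. The \emph{slack matrix} of a polytope $P=\{x\mid Ax\leqslant b\}$ has entries $b_i-A_iv$, where $v$ ranges over the vertices of $P$.

\begin{thm}[\cite{Yan}, see also \cite{FMPTW}]\label{thm:fact}
If $\dim P\geqslant1$ and a slack matrix of $P$ is a sum of $r$ nonnegative matrices of rank one, then $\xc(P)\leqslant r$.
\end{thm}

\begin{lem}[\cite{Yan}]\label{lem:EF}
Let $G$ be a perfect graph on $n$ vertices whose clique vs.\ stable set problem has a deterministic protocol with $b$ bits. Then $\xc(\STAB(G))\leqslant 2^b+n$, and $G$ has a CS-separator of size at most $2^b$.
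\end{lem}

\begin{proof}
By~\cite{Chv}, $\STAB(G)$ is described by $x\geqslant0$ and the inequalities $\sum_{v\in Q}x_v\leqslant1$ for cliques $Q$. The slack of the latter at a stable set $S$ is $1-|Q\cap S|$. The protocol partitions the $1$-entries of this $0/1$-matrix into at most $2^b$ rectangles. The nonnegativity constraints add $n$ rows, and Theorem~\ref{thm:fact} applies. For the separator, take the union of the cliques of each rectangle.
\end{proof}

A \emph{hole} is an induced cycle of length at least $4$. A graph is \emph{Berge} if neither it nor its complement has an odd hole. Perfect graphs are Berge, and this is all we need about them from now on.

\section{Finding Odd Holes}\label{sec:holes}

We write $N(A)$ for the set of vertices with a neighbor in $A$, and $N[A]:=N(A)\cup A$. Disjoint sets are \emph{anticomplete} if no edge joins them, and \emph{complete} if all edges between them are present. Their \emph{density} is the fraction of pairs between them that are edges. The \emph{share} of a set $A$ in $U$ is $|A\cap U|/|U|$.

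Put $\theta:=10^{-12}$ and let $0<\delta\leqslant\theta$. A nonempty set $U$ is \emph{sparse} if $N[u]$ has share at most $\theta$ in $U$ for every $u\in U$. It is \emph{dense} if it is sparse in the complement graph.

A pair $(X,Z)$ of disjoint nonempty sets is \emph{$\delta$-spread} if two conditions hold:
\begin{itemize}
\item the neighborhood of every vertex of either set has share at most $\theta$ in the other set;
\item the density between any $X'\subseteq X$ and $Z'\subseteq Z$ of shares at least $\theta$ exceeds $\delta$.
\end{itemize}
Given such a pair, a subset of $X$ or of $Z$ is \emph{fat} if its share in that set is at least $\delta^{10}$. We call $W\in\{X,Z\}$ \emph{coherent} if no subset of $W$ of share at least $\theta$ forms a pure pair with a fat set. The following consequences are immediate.

\begin{enumerate}[(F1)]
\item If $X'\subseteq X$ has share at least $\theta$, then all but $\theta|Z|$ vertices of $Z$ have more than $\delta^2|X|$ neighbors in $X'$. The same holds with $X$ and $Z$ exchanged.
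\item If $W$ is coherent and $P$ is fat, then all but $\theta|W|$ vertices of $W\setminus P$ have a neighbor in $P$. The same holds for non-neighbors.
\end{enumerate}

\subsection{Paths and Covers}

\begin{lem}\label{lem:three}
Let $s>0$ and let $Y_1,Y_2,Y_3$ be disjoint sets of at least $10s$ vertices each. Suppose that the graph induced on their union has maximum degree at most $s$, and has no two anticomplete sets of size at least $s$. Then some induced three-vertex path has one vertex in each $Y_i$.
\end{lem}

\begin{proof}
The set $N(Y_1)$ contains all but $s$ vertices of $Y_2$. Choose a minimal $A\subseteq Y_1$ such that $N(A)$ contains a third of $Y_2$ or of $Y_3$, say of $Y_2$. By minimality, $N(A)$ contains at most half of $Y_3$. So there is an edge $bc$ with $b\in Y_2\cap N(A)$ and $c\in Y_3\setminus N(A)$. Add a neighbor of $b$ in $A$.
\end{proof}

The next lemma joins most pairs of vertices of $Z$ by a path of length $4$, with some freedom to avoid a given set.

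\begin{lem}\label{lem:path}
Let $(X,Z)$ be $\delta$-spread, with $X$ sparse and coherent. There is a set $Z^*\subseteq Z$ of share at least $1/2$, and for each $z\in Z^*$ there are a set $\Pi(z)\subseteq Z$ of share at least $1-5\theta$ and a probability measure $\nu_z$ on $X$, with the following property.

If $z'\in\Pi(z)$, and $F\subseteq X$ satisfies $|F|\leqslant\delta^3|X|$ and $\nu_z(F)\leqslant1/4$, then there are $a,b,a'\in X\setminus F$ such that $z,a,b,a',z'$ is a path with no chord except possibly $zz'$.
\end{lem}

\begin{proof}
Let $Z^*$ consist of the vertices with more than $\delta^2|X|$ neighbors in $X$, and fix $z\in Z^*$. By (F2), there is a minimal $A\subseteq N(z)\cap X$ such that $B:=(N(A)\cap X)\setminus N(z)$ has share at least $1/3$. By minimality, this share is at most $1/3+\theta$. Hence $R:=X\setminus(B\cup N(z))$ has share at least $1/2$. Choose a neighbor $a(b)\in A$ of each $b\in B$. Let $\nu_z$ be the distribution of $a(b)$ for uniform $b\in B$.

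Let $\Pi(z)$ consist of the $z'\in Z$ that have more than $\delta^2|X|$ neighbors in $R$ and that, for at least half of the $b\in B$, are adjacent to neither $b$ nor $a(b)$. The first condition excludes a share of at most $\theta$, by (F1). The second excludes at most $4\theta$, by Markov's inequality.

Given $z'$ and $F$, the vertices $b\in B$ with $b,a(b)\notin N(z')\cup F$ have share at least $1/12-\delta^3$ in $X$. The set $(N(z')\cap R)\setminus F$ is fat. By (F2), it contains a neighbor $a'$ of such a vertex $b$. Take $a=a(b)$.
\end{proof}

\begin{lem}\label{lem:cover}
Let $(X,Z)$ be $\delta$-spread and let $Z^*\subseteq Z$ have share at least $1/2$. For each $z\in Z^*$, let $\Pi(z)\subseteq Z$ have share at least $1-10\theta$. Then there are $z'\in Z$ and $T\subseteq Z^*$ such that
\begin{enumerate}[(i)]
\item $|T|\leqslant1/\delta$, and $z'\in\Pi(z)$ for all $z\in T$;
\item $N(z')\setminus N(T)$ has share at least $\delta^2/2$ in $X$;
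\item $N(T)\setminus N(z')$ has share at least $1/200$ in $X$.
\end{enumerate}
\end{lem}

\begin{proof}
Sort $X$ by degree into $Z^*$. This gives a number $p$ and a partition $X=X^-\cup X^+$ into sets of share at least $1/3$, with degrees at most $p$ on $X^-$ and at least $p$ on $X^+$. Since the pair is $\delta$-spread, $p>\delta|Z^*|$.

For $z'\in Z$, let $Z(z'):=\{z\in Z^*\mid z'\in\Pi(z)\}$. Let $Y$ be the set of $x\in X^+$ with at least $p/2$ neighbors in $Z(z')$. For uniform $z'$, each $x\in X^+$ lies outside $Y$ with probability at most $20\theta$. So $Y$ contains half of $X^+$ with probability at least $1-40\theta$. By (F1), we can fix $z'$ such that $Y$ has share at least $1/6$ and $P:=N(z')\cap X^-$ has share at least $\delta^2$.

We build $T$ greedily, as long as $N(T)$ contains less than $1/20$ of $Y$. For $z\in Z(z')$, put
\[
g(z):=\frac{|(N(z)\cap Y)\setminus N(T)|}{|Y|},\qquad
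h(z):=\frac{|N(z)\cap P|}{|P|}+\frac{p}{|Z^*|}.
\]
Summing over $Z(z')$ gives $\sum g\geqslant p/4$ and $\sum h\leqslant2p$. Hence some $z$ has $g(z)\geqslant h(z)/8>0$, and we add it to $T$. Each step has $g(z)\leqslant6\theta$. So at the end
\[
\sum_{z\in T}h(z)\leqslant8\,(1/20+6\theta)<1/2 .
\]
This gives (i) and (ii). The share in (iii) is at least $1/120-\theta$.
\end{proof}

\subsection{Short Holes}

\begin{lem}\label{lem:dense}
Let $(X,Z)$ be $\delta$-spread. Suppose that $Z$ is dense, and that $X$ is coherent and either sparse or dense. Then there is a hole of length $5$.
\end{lem}

\begin{proof}
If $X$ is sparse, apply Lemma~\ref{lem:path} with $F=\emptyset$ and with $z'\in\Pi(z)$ adjacent to $z$.

If $X$ is dense, apply Lemma~\ref{lem:cover} with $Z^*=Z$ and $\Pi(z)=N(z)\cap Z$. By coherence, $X$ has nonadjacent vertices $x\in N(T)\setminus N(z')$ and $x'\in N(z')\setminus N(T)$. Let $z\in T$ be adjacent to $x$. All but $4\theta|X|$ vertices $y\in X$ are adjacent to $x$ and $x'$ and to neither $z$ nor $z'$. For such a $y$, the cycle $z,x,y,x',z'$ is a hole.
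\end{proof}

\begin{lem}\label{lem:sparse}
Let $(X,Z)$ be $\delta$-spread, with $X$ and $Z$ both sparse and both coherent. Then there is a hole of length $5$ or $7$.
\end{lem}

\begin{proof}
Suppose not. Take $v\in Z$ such that $N(v)\cap X$ is fat. By (F2), there is a minimal $A\subseteq N(v)\cap X$ such that $B_0:=N(A)\setminus N[v]$ has share at least $1/3$ in $X$ or in $Z$. By minimality, $R:=(X\cup Z)\setminus(N[v]\cup N(A))$ has share at least $1/2$ in both.

Any two nonadjacent vertices of $B_0$ are joined by an induced path of length $2$, $3$ or $4$ with interior in $A\cup\{v\}$. This interior is anticomplete to $R$. Therefore no two vertices of $B_0$ are joined both by an induced path of length $2$ and by an induced path of length $3$ with interiors in $R$. This is all we use about $A$ and $v$. So by symmetry we may assume that $B_0$ has share at least $1/3$ in $Z$.

Write $R_X:=R\cap X$ and $R_Z:=R\cap Z$. Let $B$ consist of the vertices of $B_0\cap Z$ with more than $\delta^2|X|$ neighbors in $R_X$. By (F1), $B$ has share at least $1/4$. For $b\in B$, let $E(b)$ be the set of $b'\in B$ joined to $b$ by an induced path of length $3$ with interior in $R$. No vertex of $E(b)$ has a neighbor in the fat set $N(b)\cap R_X$. Hence
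\begin{equation}\label{eq:E}
|E(b)|\leqslant\theta|Z|.
\end{equation}

\emph{Step 1.} Let $b\in B$ and $x\in R_X$ be adjacent. We claim that $(N(x)\cap R_Z)\setminus N(b)$ is not fat. Indeed, every vertex of $B\setminus(N[b]\cup N(x))$ with a neighbor in this set lies in $E(b)$. If the set were fat, (F2) would contradict~\eqref{eq:E}.

\emph{Step 2.} Call an edge $xz$ with $x\in R_X$ and $z\in R_Z$ \emph{tight} if $x$ has at most $\delta^5|Z|$ neighbors in $B\setminus N(z)$. By Step 1, there are at most $\delta^{10}|X||Z|^2$ induced paths $b,x,z$ in $B\times R_X\times R_Z$. So at most $\delta^5|X||Z|$ edges between $R_X$ and $R_Z$ are not tight.

By (F1), the vertices of $R_X$ with more than $\delta^2|Z|$ neighbors in $B$ have share at least $1/3$. They send more than $\delta|X||Z|/6$ edges to $R_Z$, and at least $\delta^2|X||Z|$ of these are tight. By averaging, there are $b\in B$ and $z\in R_Z$ such that
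\[
P:=\{x\in R_X\cap N(b)\mid xz\text{ is a tight edge}\}
\]
has share at least $\delta^4$ in $X$.

\emph{Step 3.} The set $B':=B\setminus(N[b]\cup N(z)\cup E(b))$ has share at least $1/4-3\theta$. By (F1) and (F2), some $w\in R_X\setminus N(b)$ has more than $\delta^2|Z|$ neighbors in $B'$ and has a neighbor $x\in P$. Since $xz$ is tight, $x$ has at most $\delta^5|Z|$ neighbors in $B'$. So some $b'\in B'$ is adjacent to $w$ but not to $x$. The induced path $b,x,w,b'$ shows that $b'\in E(b)$, a contradiction.
\end{proof}

In the protocol, it is expensive to ensure that $Z$ is coherent. The two remaining lemmas avoid this assumption.

\begin{lem}\label{lem:seven}
Let $X,X',Z$ be disjoint sparse sets. Suppose that $(X,Z)$ and $(X',Z)$ are $\delta$-spread, with $X$ and $X'$ coherent in their respective pairs. Suppose also that the neighborhood of each vertex of $X$ or $X'$ has share at most $\delta^4$ in the other of these two sets. Then there is a hole of length $7$.
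\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:path} to $(X,Z)$. For $z\in Z^*$, let $F_z:=\{x\in X'\mid\nu_z(N(x)\cap X)>1/8\}$. Double counting gives $|F_z|\leqslant8\delta^4|X'|$.

Apply Lemma~\ref{lem:cover} to $(X',Z)$ with the sets $\Pi(z)\setminus N[z]$, obtaining $z'$ and $T$. The union of the $F_z$ over $z\in T$ has share at most $8\delta^3$ in $X'$. By coherence, $X'$ has an edge $xx'$ outside this union, with $x\in N(T)\setminus N(z')$ and $x'\in N(z')\setminus N(T)$.

Let $z\in T$ be adjacent to $x$, and let $F:=(N(x)\cup N(x'))\cap X$. Then $|F|\leqslant\delta^3|X|$ and $\nu_z(F)\leqslant1/4$. With the path given by Lemma~\ref{lem:path}, the cycle $z,a,b,a',z',x',x$ is a hole.
\end{proof}

\subsection{Long Holes}

\begin{lem}\label{lem:long}
Let $L\geqslant1000$ be an integer and $\delta=2^{-L}$. Let $(X,Z)$ be $\delta$-spread, with $X$ dense and $Z$ sparse. Suppose that each vertex of $Z$ has at most $|X|/L^2$ neighbors in $X$, and that $Z$ has no two anticomplete subsets of share at least $\theta$. Then there is an odd hole.
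\end{lem}

\begin{proof}
We build the following structure in rounds. After round $j$, there are $j$ pairwise adjacent \emph{roots} in $X$ and disjoint sets $R,B_1,\ldots,B_m\subseteq Z$, each of share at least $10^{-j}$. Each root is assigned to one $B_i$, and each $B_i$ has at least one root. For each root $x$ of $B_i$ and each $b\in B_i$, there is an induced path $\Gamma(x,b)$ from $x$ to $b$ with interior in $Z$. Its length lies between $2$ and $3L$, and its parity depends only on $x$. Moreover:
\begin{enumerate}[(a)]
\item $\Gamma(x,b)-b$ is disjoint from, and anticomplete to, $R$ and all $B_l$ with $l\neq i$;
\item for distinct roots $x,x'$, the paths $\Gamma(x,b)-b$ and $\Gamma(x',b')-b'$ are disjoint, and $xx'$ is the only edge between them.
\end{enumerate}
Initially $R=Z$ and $m=0$.

Suppose that some $B_i$ has three roots. Two of them have the same parity, and their paths to any $b\in B_i$ form an odd hole.

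Suppose that $m=5$. Pick one root for each $B_i$; three of these have the same parity. Lemma~\ref{lem:three} gives an induced path $b,b'',b'$ through the three corresponding sets. Together with the paths from $b$ and $b'$ to their chosen roots, it forms an odd hole.

One of these two events occurs by round $9$. It remains to carry out a round when neither has occurred.

\emph{Step 1: an expanding subset of $R$.} Take a maximal $E\subseteq R$ with $|E|\leqslant2\theta|Z|$ and $|N[E]\cap R|\leqslant2|E|$. The set $R':=R\setminus N[E]$ has share at least $10^{-8}-4\theta$ and is anticomplete to $E$. Hence $|E|<\theta|Z|$. By maximality, every nonempty $P\subseteq R'$ with $|P|\leqslant\theta|Z|$ satisfies $|N[P]\cap R'|>2|P|$.

\emph{Step 2: the new root.} Choose $x\in X$ adjacent to all roots and with more than $\delta^2|Z|$ neighbors in $R'$. These conditions exclude a share of at most $9\theta$. We also require that, for each $i$ and all but a tenth of the $b\in B_i$, no vertex of $Z$ on a path ending at $b$ is adjacent to $x$. These paths have at most $6L$ vertices in $Z$. By Markov's inequality, the requirement excludes a share of at most $4\cdot60/L$. So $x$ exists. Delete the exceptional vertices $b$ from each $B_i$.

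\emph{Step 3: the new paths.} Run a breadth-first search from $x$ in the graph induced on $R'\cup\{x\}$. By Step 1, it reaches $\theta|Z|$ vertices of $R'$ within distance $2L+1$. Those vertices have neighbors in all but a share $\theta$ of the rest of $Z$. Let $J$ be the shortest initial segment of the search order such that $N(J)$ contains a third of one of $R,B_1,\ldots,B_m$. Then $|J\cap Z|\leqslant2\theta|Z|$, and $N(J)$ contains at most half of each of these sets.

If $N(J)$ contains a third of some $B_i$, assign $x$ to one such $B_i$ and replace $B_i$ by $B_i\cap N(J)$. Otherwise, assign $x$ to the new set $(R\cap N(J))\setminus(J\cup N(x))$. For each $b$ in the set assigned to $x$, let $\Gamma(x,b)$ be a shortest path from $x$ to $b$ with interior in $J$. Keep only the $b$ whose paths have the more common parity. Finally, remove $N[J]$ from $R$ and from all the other $B_l$.

Every set now has at least a tenth of the size of the set it came from. Property (a) holds by the last removal and because a new set lies in the old $R$. Property (b) holds by Step 2 and because $J\setminus\{x\}$ lies in the old $R$.
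\end{proof}

\section{Pure Pairs and Homogeneous Pairs}\label{sec:structure}

A pair of disjoint sets is \emph{$\delta$-homogeneous} if its density is at most $\delta$ or at least $1-\delta$. A pair of density at most $\sigma$ can be \emph{pruned}: delete from each side the vertices whose neighborhood has share above $2\sigma$ in the other side. At least half of each side remains, and all neighborhoods then have share at most $4\sigma$ in the other side.

We need the following standard form of R\"odl's theorem.

\begin{thm}[\cite{Rodl}]\label{thm:rodl}
For every graph $H$ and $\eta>0$ there is $\gamma>0$ with the following property. Every graph $G$ with no induced copy of $H$ has a set $U$ of at least $\gamma|V(G)|$ vertices such that $G[U]$ or its complement has maximum degree at most $\eta|U|$.
\end{thm}

We apply it with $H$ a cycle of length $5$. In the next two statements, each set is contained in $X$ or in $Z$, and its share refers to the one that contains it.

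\begin{thm}\label{thm:one}
There is $c_0>0$ such that the following holds for $0<\delta\leqslant c_0$. If $X,Z$ are disjoint sets of at least $1/c_0$ vertices each in a Berge graph, then there is
\begin{enumerate}[(i)]
\item a pure pair $(A,B)$ with shares at least $c_0$ and $\delta^{11}$, respectively; or
\item a $\delta$-homogeneous pair $X'\subseteq X$, $Z'\subseteq Z$ with both shares at least $c_0$.
\end{enumerate}
\end{thm}

\begin{proof}
Put $\sigma:=\theta/4$ and $\eta:=\sigma^3/20$. Take $\gamma\leqslant1$ from Theorem~\ref{thm:rodl}, and let $c_0:=\gamma\eta$. Suppose that (i) and (ii) fail. Theorem~\ref{thm:rodl} gives $X_1\subseteq X$ and $Z_1\subseteq Z$ of shares at least $\gamma$. Within each of them, in the graph or in its complement, all closed neighborhoods have share at most $\sigma^3/10$. We may complement the whole graph whenever convenient.

\emph{Case 1: some $\sigma$-homogeneous pair has shares at least $\sigma^2$ in $X_1$ and $Z_1$.} Assume that its density is at most $\sigma$, and prune it to obtain $(X_2,Z_2)$. Each of $X_2,Z_2$ is sparse or dense. Their shares in $X$ and $Z$ are at least $\gamma\sigma^2/2$, which is at least $c_0/\theta$ and at least $\delta$. Since (ii) fails, the pair is $\delta$-spread. Since (i) fails, both sets are coherent. If one of them is dense, Lemma~\ref{lem:dense} gives an odd hole. Otherwise Lemma~\ref{lem:sparse} does.

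\emph{Case 2: there is no such pair.} Assume that $X_1$ is sparse. Consider a subset of $X_1$ of share at least $\sigma^2$. All but $2\sigma^2|Z_1|$ vertices of $Z_1$ are adjacent to at least a fraction $\sigma$ of it and nonadjacent to at least a fraction $\sigma$ of it. So we can successively choose $z_1,z_2,z_3\in Z_1$ whose neighborhoods split $X_1$ into eight cells of share at least $\sigma^3$. We choose them pairwise nonadjacent if $Z_1$ is sparse, and pairwise adjacent if $Z_1$ is dense.

Suppose that they are nonadjacent. Since (i) fails, $X_1$ has an edge $xx'$ with $x\in N(z_1)\setminus N(z_2)$ and $x'\in N(z_2)\setminus N(z_1)$. Some common neighbor $y\in X_1$ of $z_1$ and $z_2$ is adjacent to neither $x$ nor $x'$. Then $z_1,x,x',z_2,y$ is a hole.

Suppose that they are adjacent. Let $Y_i$ be the cell adjacent to $z_i$ only. Lemma~\ref{lem:three}, with $s=\sigma^3|X_1|/10$, gives an induced path through $Y_1,Y_2,Y_3$ in some order. With the two vertices $z_i$ that belong to its ends, it forms a hole of length $5$.

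Each case contradicts the assumption that the graph is Berge.
\end{proof}

We now improve the size of $B$ in the case $A\subseteq Z$.

\begin{thm}\label{thm:two}
There is $c>0$ such that the following holds for all sufficiently large integers $L$. If $X,Z$ are disjoint sets of at least $L$ vertices each in a Berge graph, then there is
\begin{enumerate}[(i)]
\item a pure pair $(A,B)$ with $A\subseteq X$ and shares at least $c$ and $2^{-60L}$; or
\item a pure pair $(A,B)$ with $A\subseteq Z$ and shares at least $c$ and $L^{-60}$; or
\item a $2^{-L}$-homogeneous pair $X'\subseteq X$, $Z'\subseteq Z$ with both shares at least $c$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $\gamma$ from Theorem~\ref{thm:rodl} for $\eta:=\theta c_0^2/24$, and put $c:=\theta\gamma c_0^2/12$ and $\delta:=2^{-L}$. Suppose that (i)--(iii) fail. Let $X_1\subseteq X$ and $Z_1\subseteq Z$ be given by Theorem~\ref{thm:rodl}. Every subset of share at least $c_0^2/12$ in $X_1$ or $Z_1$ is sparse or dense, like the set that contains it.

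Apply Theorem~\ref{thm:one} to $X_1,Z_1$ with parameter $L^{-3}$. Its first outcome would give (i) or (ii). So, after complementing if necessary and pruning, we obtain $X_2\subseteq X_1$ and $Z_2\subseteq Z_1$ of shares at least $c_0/2$. The neighborhood of each vertex of either set has share at most $4L^{-3}$ in the other.

Let $X'\subseteq X_2$ be any subset of share at least $c_0/6$. Since (iii) fails, $(X',Z_2)$ is $\delta$-spread. Since (i) fails, $X'$ is coherent in this pair. Since (ii) fails, $Z_2$ has no two anticomplete subsets of share at least $\theta$.

If $Z_2$ is dense, Lemma~\ref{lem:dense} gives an odd hole. If $Z_2$ is sparse and $X_2$ is dense, Lemma~\ref{lem:long} does.

Finally, suppose that both are sparse. Split $X_2$ into two nearly equal parts and apply Theorem~\ref{thm:one} to them with parameter $\delta^5$. Its first outcome would give (i). So we obtain a $\delta^5$-homogeneous pair. Its density is at most $\delta^5$, because degrees within $X_1$ are at most $\eta|X_1|$. Pruning gives disjoint $X',X''\subseteq X_2$ of shares at least $c_0/6$, with neighborhoods of share at most $4\delta^5\leqslant\delta^4$ between them. Lemma~\ref{lem:seven}, applied to $X',X'',Z_2$, gives an odd hole.
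\end{proof}

\section{A Subquadratic Protocol}\label{sec:protocol}

Fix a Berge graph $G$ on $n$ vertices. Alice holds a clique $Q$ and Bob a stable set $S$. The players \emph{discard} a set when both know that it is disjoint from $Q\cap S$. The protocol works in phases, each of which shrinks a set $V$ that is known to contain $Q\cap S$.

\begin{lem}\label{lem:phase}
There is $\kappa>0$ such that the following holds for all sufficiently large integers $L$. If $|V|=v\geqslant4^L$, then the players can carry out a phase that ends in one of two ways:
\begin{itemize}
\item a \emph{short} phase uses $O(L\log L)$ bits and discards at least $\kappa v$ vertices of $V$;
\item a \emph{long} phase uses $O((L+\log n)\log L)$ bits and leaves at most $3\cdot2^{-L}v$ vertices.
\end{itemize}
\end{lem}

\begin{proof}
The set $V$ stays fixed during the phase. The players maintain a remainder $R\subseteq V$, initially $R=V$. They perform rounds as long as $|R|>2^{-L}v$. Each round ends the phase or removes a constant fraction of $R$, so there are $O(L)$ rounds.

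\emph{Step 1: preparing a round.} This step needs no communication. Start with $D=\emptyset$, and repeat the following while $|D\cap R|\leqslant|R|/2$ and $|D|\leqslant v/2$. Let $Z$ consist of $\lfloor|R\setminus D|/2\rfloor$ vertices of $R\setminus D$, and let $X:=V\setminus(D\cup Z)$. Then $|Z|\geqslant|R|/5$ and $|X|\geqslant v/4$. Apply Theorem~\ref{thm:two}. In outcome (i) or (ii), record the pure pair $(A,B)$ and its outcome, and add $B$ to $D$. In outcome (iii), stop.

The recorded sets $B$ are disjoint. Hence there are $2^{O(L)}$ recorded pairs of type (i), and $O(L^{60})$ of type (ii).

\emph{Step 2: completing a round.} Suppose first that Step 1 stopped with a homogeneous pair $(X',Z')$. The players give it a new index $i$, put $Z_i:=Z'$, and remove $Z_i$ from $R$. If the density is small, the index belongs to Alice, and $X_i$ is the set of vertices of $X'$ with at most $2^{1-L}|Z_i|$ neighbors in $Z_i$. If the density is large, the index belongs to Bob, and $X_i$ is defined using non-neighbors. In both cases $|X_i|\geqslant cv/8$ and $|Z_i|\geqslant c|R|/5$, where $|R|$ is the size before the removal.

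Suppose instead that Step 1 ended because $D$ became large. Alice says whether $Q$ meets the set $B$ of some recorded anticomplete pair. If so, she sends the type of one such pair and its number within that type. Bob does the same for $S$ and the complete pairs. A player whose set meets $B$ misses $A$. There are three possibilities.
\begin{itemize}
\item A pair of type (i) is named, at a cost of $O(L)$ bits. Its set $A$ has at least $cv/4$ vertices and is discarded. The phase ends as a short phase.
\item Otherwise, suppose a pair of type (ii) is named, at a cost of $O(\log L)$ bits. Its set $A$ contains at least $c|R|/5$ vertices of $R$. It is discarded and removed from $R$.
\item No pair is named, at a cost of $O(1)$ bits. Then $D$ is discarded. If $|D|>v/2$, the phase ends as a short phase. If not, removing $D$ from $R$ halves $R$.
\end{itemize}
All rounds together cost $O(L\log L)$ bits.

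\emph{Step 3: choosing vertices.} If the phase has not ended, then $Q\cap S\subseteq R\cup\bigcup_iZ_i$ and $|R|\leqslant2^{-L}v$. For a nonempty set $I$ of indices, let $X(I)$ be the set of vertices that lie in at least $c|I|/16$ of the sets $X_i$ with $i\in I$. Double counting gives $|X(I)|\geqslant cv/16$.

Alice privately runs the following procedure, starting with the set $I$ of her indices. She picks a vertex $x\in Q\cap X(I)$, removes from $I$ all $i$ with $x\in X_i$, and repeats until $I$ is empty. She \emph{fails} if $Q\cap X(I)=\emptyset$ at some point. If she does not fail, she picks $O(\log L)$ vertices, since there are $O(L)$ indices. Bob does the same with $S$ and his indices.

Before any vertex is sent, each player announces whether they failed. A player who failed sends the corresponding set $I$, using $O(L)$ bits. Then $X(I)$ is discarded, and the phase ends as a short phase.

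If neither failed, both send their vertices, using $O(\log L\,\log n)$ bits. For each index $i$ of Alice, the players now know a vertex $x\in Q\cap X_i$. Since $x\notin Z_i$, we have $Q\cap Z_i\subseteq N(x)$. So all but $2^{1-L}|Z_i|$ vertices of $Z_i$ are discarded. The same holds for Bob's indices. The sets $Z_i$ are disjoint, so at most $2^{-L}v+2^{1-L}v$ vertices remain.
\end{proof}

\begin{thm}\label{thm:protocol}
For every Berge graph on $n$ vertices, the clique vs.\ stable set problem has a deterministic protocol with $O(\log^{3/2}n\,\log\log n)$ bits.
\end{thm}

\begin{proof}
We may assume that $n$ is large. Put $L:=\lceil\sqrt{\log n}\,\rceil$. Starting from $V=V(G)$, apply Lemma~\ref{lem:phase} until $|V|<4^L$. There are $O(\log n)$ short phases and $O((\log n)/L)$ long phases. Finish with Yannakakis's protocol on $G[V]$, which takes $O(L^2)$ bits. The total is
\[
O\Big(\log n\cdot L\log L+\frac{\log n}{L}\,(L+\log n)\log L+L^2\Big)
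=O(\log^{3/2}n\,\log\log n).\qedhere
\]
\end{proof}

Lemma~\ref{lem:EF} now gives our main result.

\begin{thm}\label{thm:main}
Every perfect graph $G$ on $n$ vertices satisfies
\[
\xc(\STAB(G))\leqslant n^{O(\sqrt{\log n}\,\log\log n)},
\]
and has a CS-separator whose size obeys the same bound.
\end{thm}

\section{Concluding Remarks}\label{sec:remarks}

The slack matrix of the stable set polytope of a perfect graph can be computed in expectation with $\log n+O(1)$ qubits~\cite{FMPTW}. Theorem~\ref{thm:protocol} computes it classically with $\log^{3/2+o(1)}n$ bits. For the clique vs.\ stable set matrices of general graphs, the exponent $2$ cannot be lowered~\cite{GPW,BBGJK}. Thus perfect graphs are strictly easier than the worst case.

Our bound concerns the size of the LP. We have not shown that the pairs in Theorem~\ref{thm:two} can be found efficiently, and we make no claim about the time needed to write the LP down.

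The main question remains whether $\xc(\STAB(G))$ is polynomial for perfect graphs. The exponent $3/2$ balances two costs. A pure pair whose small side has share $2^{-O(L)}$ costs $O(L)$ bits to name, and may remove only a constant fraction of the graph. A vertex costs $\log n$ bits to name, and our homogeneous pairs guarantee only a gain of $2^{\Omega(L)}$. One route to a smaller exponent would be to replace the named vertices by descriptions of $O(L)$ bits that confine their neighborhoods almost as well.

\end{document}
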